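\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{spt}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sn}{sn}
\renewcommand\div{\operatorname{div}}
\renewcommand*\d{\mathop{}\!\mathrm{d}}
\newcommand{\pr}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}

\title[Widths and least area in balls]{Widths of balls and the least area of free boundary minimal submanifolds}
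\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that in every space form ball, and in every dimension and codimension, the equatorial balls are the unique free boundary minimal submanifolds of least area. This least area equals the width. Both statements extend to rotationally symmetric balls whose radial curvature is at least their tangential curvature, where we also obtain a sharp estimate for stationary varifolds.
\end{abstract}
\maketitle

\section{Introduction}

Consider a Riemannian $n$-ball $(M,g)$. Its $k$-dimensional width is
\[
\omega^k(M)=\inf_{\Phi}\sup_t\area(\Phi(t)),
\]
where $\Phi$ ranges over the sweepouts of $M$ by relative $k$-cycles mod $2$. By Almgren's min-max theory \cite{Al65}, the width is a critical value of area: it is the mass of a weak free boundary minimal submanifold. In general there may be critical points of much smaller area.

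Write $B^n_{R;K}$ for a geodesic ball of radius $R$ in the simply connected space form of curvature $K$. An \emph{equatorial ball} in $B^n_{R;K}$ is a totally geodesic copy of $B^k_{R;K}$ through the centre. Zhu \cite{Zh22} showed that $\omega^k(B^n_{R;K})=\area(B^k_{R;K})$, assuming $R\le\frac{\pi}{2\sqrt K}$ when $K>0$. He raised the question of whether this number bounds the area of every free boundary minimal submanifold from below, in any codimension. We show that it does, for all radii:

\begin{theorem}\label{thm:main}
Let $1\le k<n$, $K\in\R$ and $R>0$, with $R<\frac{\pi}{\sqrt K}$ if $K>0$. Then every compact, immersed, free boundary minimal submanifold $\Sigma^k$ of $B^n_{R;K}$ satisfies
\[
\area(\Sigma)\ge\area(B^k_{R;K})=\omega^k(B^n_{R;K}).
\]
Equality holds only if $\Sigma$ is an equatorial ball.
\end{theorem}

For $K=0$ the area bound is due to Fraser-Schoen \cite{FS11} when $k=2$, and to Brendle \cite{Br12} for all $k$; it was extended to varifolds in \cite{Zh22}. For $K>0$ and $R\le\frac{\pi}{2\sqrt K}$, Freidin-McGrath \cite{FM20,FM19} proved it when $k=2,4,6$, and reported that their construction appears to break down at $k=8$. In the hemisphere it follows by reflection. Finally, Zhu \cite{Zh22} deduced it from the width for embedded hypersurfaces, again with $R\le \frac{\pi}{2\sqrt K}$ if $K>0$. We know of no earlier sharp bound in higher codimension for hyperbolic balls.

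Our proof needs neither smoothness nor constant curvature. Let $M^n_{h,R}$ be the ball $\{r\le R\}$ with a smooth metric $\d r^2+h(r)^2g_{\Sph^{n-1}}$; its equatorial balls are copies of $M^k_{h,R}$. We assume that the radial curvature is at least the tangential curvature, that is,
\begin{equation}\tag{$*$}\label{eq:star}
-\frac{h''}{h}\ge\frac{1-(h')^2}{h^2}\qquad\text{on }(0,R].
\end{equation}
Space form balls satisfy \eqref{eq:star} with equality. Other examples are the centred balls for the self-shrinker and self-expander metrics, and the balls about a pole of an oblate ellipsoid of revolution. With $\beta_k=\area(\Sph^k)$, the general statement is as follows.

\begin{theorem}\label{thm:general}
Let $1\le k<n$, and suppose that $M=M^n_{h,R}$ satisfies \eqref{eq:star}.
\begin{enumerate}[(i)]
\item The width is $\omega^k(M)=\area(M^k_{h,R})$.
\item Every nonzero, integral, free boundary stationary $k$-varifold $V$ in $M$ satisfies
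\begin{equation}\label{eq:main}
\frac{\|V\|(M\setminus\pr M)}{\area(M^k_{h,R})}+\frac{\|V\|(\pr M)}{\beta_k\,h(R)^k}\ge1.
\end{equation}
Equality holds if and only if $V$ is an equatorial ball or a great $k$-sphere of $\pr M$, with multiplicity one.
\item Every compact, immersed, free boundary minimal submanifold $\Sigma^k$ of $M$ has $\area(\Sigma)\ge\area(M^k_{h,R})$, with equality only for equatorial balls.
\end{enumerate}
\end{theorem}

The two terms in \eqref{eq:main} must be weighted differently, since great spheres of $\pr M$ are free boundary stationary, and in a large spherical cap they have small area. If $\pr M$ is convex, as it is throughout the range of \cite{Zh22}, then \eqref{eq:main} shows that the width is the least mass of any nonzero integral free boundary stationary varifold, and that only equatorial balls realise it (Corollary \ref{cor:mass}).

Part (i) uses the comparison method of Gromov \cite{Gr10}, as carried out by Akopyan-Karasev \cite{AK20} and Zhu \cite{Zh22}. Akopyan-Karasev already treated spherical caps of every radius, in the language of waists. Our addition here is that \eqref{eq:star} is a convexity condition which makes the comparison work (Section \ref{sec:comp}).

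The main new result is part (ii), proven in Section \ref{sec:direct}. The arguments of \cite{Br12,FM20,FM19} rest on a vector field with a pole on the boundary. We instead identify $M$ conformally with the Euclidean unit ball, and study the Euclidean balls which touch $\Sigma$ and are orthogonal to one of the spheres $\{|x|=\rho\}$, $0<\rho<1$. On the set of their centres we place a measure whose total mass is the equatorial area, whatever $\Sigma$ may be. A Jacobian estimate then bounds this mass by $\area(\Sigma)$.

Jacobian estimates on the normal bundle are familiar from Heintze-Karcher \cite{HK78}, and from the isoperimetric inequalities of Almgren \cite{Al86} and Brendle \cite{Br21}. Their derivation from a weak maximum principle for singular sets follows ideas of Ambrosio-Soner \cite{AS96} and Santilli \cite{Sa18,Sa19}. What is particular to our argument is the choice of balls and of the measure, for which the integral over each normal space can be computed exactly in any codimension.

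In Section \ref{sec:estimates} we deduce part (iii), together with the sharp isoperimetric inequality for free boundary minimal submanifolds of hyperbolic balls. We also show that two natural extensions are false. Condition \eqref{eq:star} cannot be dropped, and the area bound, unlike the width bound, fails for geodesic balls under an upper curvature bound, even with arbitrarily good pinching.

\section{Preliminaries}

Throughout, $1\le k<n$. We write $B_\rho$ for the open Euclidean ball of radius $\rho$ about $0\in\R^n$, and $B=B_1$. The volume of the unit $k$-ball is $\alpha_k$, and $\beta_0=2$. We will use the beta integral
\begin{equation}\label{eq:beta}
\int_{\R^m}(1+|z|^2)^{-n/2}\d z=\frac{\pi^{m/2}\,\Gamma(\frac{n-m}2)}{\Gamma(\frac n2)}=\frac{\beta_{n-1}}{\beta_{n-m-1}},\qquad 0\le m<n.
\end{equation}

\subsection{Warped products}

We always assume that $h(r)/r$ is a smooth positive function of $r^2\in[0,R^2]$, equal to $1$ at $r=0$. The ball $B^n_{R;K}$ corresponds to $h=\sn_K$, the solution of $h''+Kh=0$ with $h(0)=0$, $h'(0)=1$. Set
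\[
\rho(r)=\exp\Big(-\int_r^R\frac{\d s}{h(s)}\Big),\qquad \psi(\rho^2)=\frac{\rho}{h}.
\]
Then $\rho/r$ is a smooth positive function of $r^2$, so $\psi$ is smooth and positive on $[0,1]$. Taking $|x|=\rho$ identifies $M^n_{h,R}$ with
\[
(\overline B,g),\qquad g=\psi(|x|^2)^{-2}\delta .
\]
In these coordinates $h(R)=1/\psi(1)$, and the equatorial area is
\begin{equation}\label{eq:A}
\cA:=\area(M^k_{h,R})=\frac{\beta_{k-1}}2\int_0^1\psi(u)^{-k}u^{\frac k2-1}\d u .
\end{equation}

\begin{lemma}\label{lem:convex}
Condition \eqref{eq:star} holds if and only if $\psi$ is convex.
\end{lemma}
\begin{proof}
Differentiating $\psi(\rho^2)=\rho/h$ twice in $r$, and using $\rho'=\rho/h$, gives
\begin{equation}\label{eq:dpsi}
\psi'(\rho^2)=\frac{1-h'}{2\rho h},\qquad \psi''(\rho^2)=\frac{-hh''-1+(h')^2}{4\rho^3h}.
\end{equation}
The second expression is nonnegative exactly when \eqref{eq:star} holds.
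\end{proof}

In the conformal coordinates, $\cdot$, $D$, $\div$, $\tr$ and $\cH^k$ refer to the Euclidean metric, and $\cH^k_g=\psi^{-k}\cH^k$ is the Hausdorff measure of $g$. When no argument is shown, $\psi$ and $\psi'$ are evaluated at $|x|^2$.

\subsection{Submanifolds}

A \emph{free boundary minimal submanifold} of $M$ is a nonempty compact $k$-manifold $\Sigma$, minimally immersed in $M$, whose boundary lies in $\pr M$ and has conormal orthogonal to $\pr M$. We allow $\pr\Sigma$ to be empty, and we allow the interior of $\Sigma$ to touch $\pr M$.

\subsection{Varifolds}

Our reference for varifolds is \cite{Si83}. An integral $k$-varifold $V$ in $M=(\overline B,g)$ is given by a rectifiable subset of $\overline B$ with an integrable integer multiplicity. We denote its Euclidean weight by $\mu$, so its weight for $g$ is $\|V\|=\psi^{-k}\mu$, and its mass is $\mathbf M(V)=\|V\|(\overline B)$. We write $T_x$ for the approximate tangent plane at $x$, and $v^\top,v^\perp$ for the components of a vector $v$ along $T_x$ and $T_x^\perp$.

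We call $V$ \emph{free boundary stationary} if its first variation for $g$ vanishes on all smooth vector fields $X$ that are tangent to $\pr B$ along $\pr B$. Explicitly,
\begin{equation}\label{eq:stat}
\int\Big(\div_{T_x}X-2k\frac{\psi'}{\psi}\,x\cdot X\Big)\psi^{-k}\d\mu=0 .
\end{equation}
Replacing $X$ by $\psi^kX$ gives the equivalent form
\begin{equation}\label{eq:stat2}
\int\div_{T_x}X\d\mu=2k\int\frac{\psi'}{\psi}\,x^\perp\cdot X\d\mu .
\end{equation}
Let $\mathcal{SV}_k(M)$ be the set of nonzero, integral, free boundary stationary $k$-varifolds. Each free boundary minimal submanifold defines an element of $\mathcal{SV}_k(M)$ whose mass is its area.

The following fact is standard; the reflection argument goes back to Gr\"uter-Jost \cite{GJ86}.

\begin{lemma}\label{lem:support}
Let $V\in\mathcal{SV}_k(M)$ and $\Sigma=\supp\|V\|$. Then $\mu\ge\cH^k|_\Sigma$, and $\Sigma$ is $(\cH^k,k)$-rectifiable.
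\end{lemma}
\begin{proof}
An integral varifold with locally bounded mean curvature has density at least $1$ everywhere on its support \cite[\S17]{Si83}. Its support therefore agrees with its underlying rectifiable set up to an $\cH^k$-null set \cite[\S3]{Si83}. By \eqref{eq:stat2}, this applies to $V$ in $B$.

For the boundary, let $\iota(x)=x/|x|^2$, which is an isometry of $\tilde g=|x|^{-2}\delta$. If $X$ is compactly supported in $\R^n\setminus\{0\}$, then $Y=X+\iota^*X$ is tangent along $\pr B$. The $\tilde g$-first variation of $V+\iota_\#V$ along $X$ equals that of $V$ along $Y$, namely
\[
\int\Big(\div_{T_x}(|x|^{-k}Y)+(D|x|^{-k})^\perp\cdot Y\Big)\d\mu .
\]
By \eqref{eq:stat2}, this is locally bounded by $C\int|Y|\d\mu$. So $V+\iota_\#V$ has locally bounded mean curvature in $\R^n\setminus\{0\}$, and the first paragraph applies to it. On $\pr B$ its underlying rectifiable set is that of $V$.
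\end{proof}

\subsection{Widths}

As in \cite{Gu07,Zh22}, a sweepout is a flat-continuous family of relative $k$-cycles mod $2$ which detects the fundamental class of $(M,\pr M)$ under Almgren's gluing homomorphism. A Lipschitz map $M\to\Sph^n$ of degree one which collapses $\pr M$ to a point takes sweepouts to sweepouts. We use Almgren's theorem that the round sphere of radius $a$ has width
\begin{equation}\label{eq:sphere}
\omega^k(\Sph^n(a))=\beta_ka^k;
\end{equation}
see \cite{Al65,Gr83}.

\section{Widths by comparison with the sphere}\label{sec:comp}

This section contains the proof of Theorem \ref{thm:general}(i). Following \cite{Gr10,AK20}, we map $M$ radially onto a sphere so as to preserve equatorial area. Define $a>0$ by $\beta_ka^k=\cA$, let $h_1(r)=a\sin(r/a)$, and define the homeomorphism $f:[0,R]\to[0,\pi a]$ by
\begin{equation}\label{eq:f}
\int_0^rh(s)^{k-1}\d s=\int_0^{f(r)}h_1(s)^{k-1}\d s .
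\end{equation}

\begin{lemma}\label{lem:contract}
If \eqref{eq:star} holds, then $h_1(f(r))\le h(r)$ for $0<r<R$.
\end{lemma}
\begin{proof}
Fix $r$ and put $\sigma=\rho(r)^2$. Take stereographic coordinates on $\Sph^n(a)$, dilated so that $\{|x|^2=\sigma\}$ is the geodesic sphere of radius $f(r)$ about the origin. The round metric is then $\ell(|x|^2)^{-2}\delta$, where $\ell$ is affine and positive on $[0,\infty)$. By \eqref{eq:f} and the choice of $a$,
\[
\int_0^\sigma\frac{u^{\frac k2-1}}{\psi(u)^{k}}\d u=\int_0^\sigma\frac{u^{\frac k2-1}}{\ell(u)^{k}}\d u,\qquad
\int_\sigma^1\frac{u^{\frac k2-1}}{\psi(u)^{k}}\d u=\int_\sigma^\infty\frac{u^{\frac k2-1}}{\ell(u)^{k}}\d u .
\]
Hence $\psi\le\ell$ at some point of $(0,\sigma)$, and at some point of $(\sigma,1)$. As $\psi-\ell$ is convex, we get $\psi(\sigma)\le\ell(\sigma)$. This is the claim, because $h(r)=\sqrt\sigma/\psi(\sigma)$ and $h_1(f(r))=\sqrt\sigma/\ell(\sigma)$.
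\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(i)]
Let $\phi:M\to\Sph^n(a)$ be the radial map $r\mapsto f(r)$. It stretches the tangential directions by $\lambda=h_1(f)/h\le1$, and the radial direction by $f'=\lambda^{1-k}$. So it does not increase $k$-areas. Since $\lambda\to1$ as $r\to0$, it is locally Lipschitz away from $\pr M$.

Compose $\phi$ with the radial self-map $r\mapsto\min\{(1+\epsilon)r,\pi a\}$ of $\Sph^n(a)$, which is $(1+\epsilon)$-Lipschitz by concavity of $h_1$. The composition is Lipschitz, is constant near $\pr M$, and has degree one. Thus \eqref{eq:sphere} gives $\cA\le(1+\epsilon)^k\omega^k(M)$, and we let $\epsilon\to0$.

For the upper bound we use cones. Define a Lipschitz map from $\overline{B^{n-k}}\times\overline{B^k}$ to $\overline{B}\subset\R^k\times\R^{n-k}$ by
\[
\Psi(y,v)=\Big(\cos\big(\tfrac\pi2|y|\big)\,v,\ |v|\sin\big(\tfrac\pi2|y|\big)\tfrac{y}{|y|}\Big),
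\]
and let $C_y=\Psi(y,\cdot)_\#B^k$. These are relative cycles, depending continuously on $y$. When $|y|=1$ they vanish mod $2$: the image is a segment, covered twice if $k=1$. Almost every point of $B$ has exactly one preimage under $\Psi$, so the $C_y$ form a sweepout. For $|y|<1$, the cycle $C_y$ is the cone over a $(k-1)$-sphere of radius $\cos(\frac\pi2|y|)$ in $\pr B$, and its $g$-area is $\cos^{k-1}(\frac\pi2|y|)\,\cA\le\cA$.
\end{proof}

\section{Mass bounds by nearest-point projection}\label{sec:direct}

We now turn to Theorem \ref{thm:general}(ii). Throughout this section $\psi$ is convex, $V\in\mathcal{SV}_k(M)$, and $\Sigma=\supp\|V\|\subset\overline B$.

\subsection{Consequences of stationarity}

We first show that $\Sigma$ meets almost every open half-space through the origin.

\begin{lemma}\label{lem:halfspace}
For almost every $e\in\Sph^{n-1}$, there is $x\in\Sigma$ with $e\cdot x>0$.
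\end{lemma}
\begin{proof}
Otherwise the convex cone $\{e\in\R^n: e\cdot x\le0\text{ for all }x\in\Sigma\}$ has positive measure, and so has an interior point $e$. Then $e\cdot x<0$ on $\Sigma\setminus\{0\}$.

Write $\hat x=x/|x|$ and consider $X=|x|e-(e\cdot x)\hat x$. This field is orthogonal to $x$ and homogeneous of degree one. Since $\mu(\{0\})=0$, we may use it in \eqref{eq:stat} by cutting off near the origin. We have
\[
\div_{T_x}X=-(e\cdot\hat x)\big(k-|\hat x^\top|^2\big)\ge0,
\]
so $|\hat x^\top|^2=k$ almost everywhere. This forces $k=1$ and $x^\perp=0$ almost everywhere. But then \eqref{eq:stat2}, applied to $(1-|x|^2)e$, gives $\int e\cdot x\d\mu=0$, a contradiction.
\end{proof}

Next is a maximum principle. The interior case is well known (see White \cite{Wh10}); for a related free boundary statement see Li-Zhou \cite{LZ21}.

\begin{lemma}\label{lem:max}
Let $f$ be smooth near $x_0\in\Sigma$, and suppose $f|_\Sigma$ has a local maximum at $x_0$.
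\begin{enumerate}[(i)]
\item If $x_0\in B$, then there is a $k$-plane $S$ such that, at $x_0$,
\[\tr_SD^2f\le2k\frac{\psi'}{\psi}\,x_0\cdot Df.\]
\item If $x_0\in\pr B$ and $x_0\cdot Df(x_0)<0$, then there is a $k$-plane $S$ such that, at $x_0$,
\[\tr_SD^2f\le k\,x_0\cdot Df.\]
\end{enumerate}
\end{lemma}
\begin{proof}
We prove the conclusion of (i) both when $x_0\in B$ and in the \emph{Neumann case}, where $x_0\in\pr B$ and $x\cdot Df=0$ along $\pr B$ near $x_0$. Subtract from $f$ the function $|x-x_0|^4$ in the first case, and $|\hat x-x_0|^4+(1-|x|)^4$ in the second. This makes the maximum strict, and affects neither the $2$-jet at $x_0$ nor the Neumann condition.

Suppose that the conclusion fails. Then there is a small ball $W$ about $x_0$ such that
\[
\mathcal L_Sf:=\tr_SD^2f-2k\frac{\psi'}{\psi}\,x\cdot Df>0\quad\text{on }W\cap\overline B\text{, for all }S,
\]
and a number $c<f(x_0)$ such that $f<c$ on $\Sigma\cap\pr W$. Let $\eta\ge0$ be smooth and nondecreasing with $\{\eta>0\}=(c,\infty)$. Let $\zeta\in C_c^\infty(W)$ equal $1$ near the compact set $\Sigma\cap W\cap\{f\ge c\}$. Then $\zeta\,\eta(f)Df$ is admissible in \eqref{eq:stat}, which gives
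\[
0=\int_W\Big(\eta'(f)|(Df)^\top|^2+\eta(f)\mathcal L_{T_x}f\Big)\psi^{-k}\d\mu .
\]
The right side is positive since $x_0\in\supp\mu$, a contradiction.

For (ii), let $\hat f(x)=f(\hat x)$ and $f_L=\hat f+L(1-|x|)^2$, where $L>0$. Since $x_0\cdot Df(x_0)<0$, there is $c>0$ with $f\ge\hat f+c(1-|x|)$ near $x_0$ in $\overline B$. Hence $f_L\le f$ near $x_0$ in $\overline B$, with equality at $x_0$. So the Neumann case applies to $f_L$, and yields a $k$-plane $S_L$ with
\[
\tr_{S_L}D^2\hat f(x_0)+2L|\pi_{S_L}x_0|^2\le0 ,
\]
where $\pi_{S_L}$ is the orthogonal projection. As $L\to\infty$, a subsequence of the $S_L$ converges to a plane $S\perp x_0$ with $\tr_SD^2\hat f(x_0)\le0$. Finally, at $x_0$ we have $D^2\hat f(v,v)=D^2f(v,v)-x_0\cdot Df$ for each unit vector $v\perp x_0$.
\end{proof}

\subsection{Touching balls}

Define a convex function on $\R^n$ by
\begin{equation}\label{eq:U}
U(q)=\max_{x\in\Sigma}\big(2q\cdot x-|x|^2\big)=|q|^2-\dist(q,\Sigma)^2,
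\end{equation}
and let $\Omega=\{0<U<1\}$. Geometrically, if $q\in\Omega\setminus\Sigma$, then the Euclidean ball about $q$ which touches $\Sigma$ is orthogonal to the sphere $\{|x|^2=U(q)\}$.

The maximisers in \eqref{eq:U} are the points of $\Sigma$ nearest to $q$. Where $U$ is differentiable, the maximiser is unique and equals $\xi(q):=\frac12DU(q)$. By Alexandrov's theorem \cite[Theorem 14.25]{Vi09}, there is a Borel set $\Omega'\subset\Omega$ of full measure such that, for each $q\in\Omega'$,
\begin{equation}\label{eq:alex}
\begin{split}
U(q+v)&=U(q)+2\xi(q)\cdot v+v\cdot Pv+o(|v|^2),\\
\xi(q+v)&=\xi(q)+Pv+o(|v|).
\end{split}
\end{equation}
Here $P=P(q)$ is symmetric and nonnegative, and the second expansion holds along the domain of $\xi$. Note that $2\xi\cdot q=U+|\xi|^2>0$ on $\Omega'$; in particular $\xi\neq0$ there.

The equatorial area can be written as an integral over $\Omega'$:

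\begin{lemma}\label{lem:total}
We have
\[
\int_{\Omega'}\psi(U)^{-k}\,U^{\frac k2-1}\,\frac{\xi\cdot q}{|q|^n}\d q=\frac{\beta_{n-1}}{\beta_{k-1}}\,\cA .
\]
\end{lemma}
\begin{proof}
For $e\in\Sph^{n-1}$, the function $u(t)=U(te)$, $t\ge0$, is convex with $u(0)\le0$. For almost every $e$ it tends to infinity, by Lemma \ref{lem:halfspace}. Then $\{0<u<1\}$ is an interval, on which $u$ increases from $0$ to $1$. Moreover $u'(t)=2\xi(te)\cdot e$ for almost every $(t,e)$. In polar coordinates $q=te$ we therefore have
\[
\frac{\xi\cdot q}{|q|^n}\d q=\tfrac12u'(t)\d t\d e ,
\]
and the result follows from \eqref{eq:A}.
\end{proof}

Let $J(q)$ be the product of the $k$ largest eigenvalues of $P(q)$; this is the $k$-dimensional Jacobian of $\xi$. For $x\in\overline B$ and $q\in\R^n$ with $u:=2q\cdot x-|x|^2\in(0,1)$, define the positive quantity
\[
\Lambda(x,q)=\begin{cases}\psi(u)/\psi(|x|^2),& x\in B,\\ x\cdot q,& x\in\pr B.\end{cases}
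\]

\begin{lemma}\label{lem:jacobian}
For each $q\in\Omega'$ we have $J(q)\,\Lambda(\xi(q),q)^k\ge1$.
\end{lemma}
\begin{proof}
Write $x=\xi(q)$, $y=q-x$ and $u=U(q)$, so that $2x\cdot y=u-|x|^2$. Let $P_\epsilon=P+\epsilon\id$, where $\epsilon>0$. If $x+w\in\Sigma$ and $v$ is small, then \eqref{eq:U} and \eqref{eq:alex} give
\[
2(q+v)\cdot(x+w)-|x+w|^2\le U(q+v)\le u+2x\cdot v+v\cdot P_\epsilon v .
\]
For small $w$ we may choose $v=P_\epsilon^{-1}w$, and this becomes
\[
f(x+w):=2y\cdot w-|w|^2+w\cdot P_\epsilon^{-1}w\le0 .
\]
Thus $f|_\Sigma$ has a local maximum at $x$, where $x\cdot Df=u-|x|^2$ and $D^2f=2(P_\epsilon^{-1}-\id)$.

If $x\in B$, then Lemma \ref{lem:max}(i) and the convexity of $\psi$ give a $k$-plane $S$ with
\[
\frac1k\tr_SP_\epsilon^{-1}\le\frac{\psi(|x|^2)+\psi'(|x|^2)(u-|x|^2)}{\psi(|x|^2)}\le\frac{\psi(u)}{\psi(|x|^2)}=\Lambda(x,q).
\]
If $x\in\pr B$, then $x\cdot Df=u-1<0$, so Lemma \ref{lem:max}(ii) gives a $k$-plane $S$ with
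\[
\frac1k\tr_SP_\epsilon^{-1}\le1+x\cdot y=\Lambda(x,q).
\]
Let $\lambda_1,\dots,\lambda_k$ be the $k$ largest eigenvalues of $P$. The trace of $P_\epsilon^{-1}$ on a $k$-plane is at least the sum of its $k$ smallest eigenvalues. So in either case the arithmetic-geometric mean inequality gives
\[
\Lambda(x,q)\ge\frac1k\sum_{i=1}^k\frac1{\lambda_i+\epsilon}\ge\prod_{i=1}^k(\lambda_i+\epsilon)^{-1/k}.
\]
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{Integrals over normal spaces}

Given $x\in\overline B\setminus\{0\}$ and a $k$-plane $T$, we continue to write $u=2q\cdot x-|x|^2$, and set
\[
\begin{gathered}
N(x,T)=\{q\in x+T^\perp:0<u<1\},\\
F(x,q)=\psi(u)^{-k}\,u^{\frac k2-1}\,\frac{x\cdot q}{|q|^n}\,\Lambda(x,q)^k .
\end{gathered}
\]
For $x\in B$, with $x^\perp$ its projection to $T^\perp$, we also define
\begin{equation}\label{eq:E}
E(x,T)=\frac{\beta_{k-1}}{\beta_k}\int_0^{\vartheta}\sin^{k-1}t\d t,\qquad \vartheta=\arctan\frac{2|x^\perp|}{1-|x|^2}.
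\end{equation}
Then $0\le E<\frac12$, and $E=0$ exactly when $x^\perp=0$.

\begin{lemma}\label{lem:fibre}
We have
\[
\frac{\beta_{k-1}}{\beta_{n-1}}\int_{N(x,T)}F(x,\cdot)\d\cH^{n-k}=
\begin{cases}\big(1-E(x,T)\big)\psi(|x|^2)^{-k},&0<|x|<1,\\[2pt]
\cA/\beta_k,&|x|=1,\ T\perp x.\end{cases}
\]
\end{lemma}
\begin{proof}
Case 1: $0<|x|<1$. Write $q=x+y$ with $y\in T^\perp$. Then
\[
u=|x|^2+2x\cdot y,\qquad |q|^2=u+|y|^2,\qquad x\cdot q=u-x\cdot y .
\]
We substitute $z=y/\sqrt u$. Given $z\in T^\perp$, the number $\sqrt u$ must be the unique positive root of $t^2-2(x\cdot z)t-|x|^2$. So $y\mapsto z$ is a diffeomorphism from $\{u>0\}$ onto $T^\perp$, and $u<1$ exactly when $2x\cdot z<1-|x|^2$. Its differential is $u^{-1/2}(\id-u^{-1}y\otimes x^\perp)$, whence
\[
\d z=u^{-\frac{n-k}2}\Big(1-\frac{x\cdot y}u\Big)\d y=u^{\frac{k-n}2-1}(x\cdot q)\d y .
\]
As $|q|^2=u(1+|z|^2)$, we obtain
\[
F\d y=\psi(|x|^2)^{-k}(1+|z|^2)^{-n/2}\d z .
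\]
By \eqref{eq:beta}, the integral of $(1+|z|^2)^{-n/2}$ over $T^\perp$ is $\beta_{n-1}/\beta_{k-1}$. If $x^\perp\ne0$, we must remove the half-space $\{z_1\ge\cot\vartheta\}$, where $z_1$ is the coordinate along $x^\perp$. Integrating out the other $n-k-1$ variables by \eqref{eq:beta}, we find that this half-space contributes
\[
\frac{\beta_{n-1}}{\beta_k}\int_{\cot\vartheta}^\infty(1+z_1^2)^{-\frac{k+1}2}\d z_1=\frac{\beta_{n-1}}{\beta_{k-1}}E(x,T).
\]

Case 2: $|x|=1$ and $T\perp x$. Now $x+T^\perp=T^\perp$. Write $q=\lambda(x+z)$, where $z\in(T\oplus\R x)^\perp$ and $\lambda=x\cdot q=\frac{1+u}2$. Then $\d\cH^{n-k}=\frac12\lambda^{n-k-1}\d u\d z$. The powers of $\lambda$ cancel, leaving
\[
F\d\cH^{n-k}=\tfrac12\psi(u)^{-k}u^{\frac k2-1}(1+|z|^2)^{-n/2}\d u\d z .
\]
By \eqref{eq:A} and \eqref{eq:beta}, the integral is $(\cA/\beta_{k-1})(\beta_{n-1}/\beta_k)$.
\end{proof}

\subsection{The main estimate}

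The following refinement of \eqref{eq:main} disregards multiplicity and retains an excess term.

\begin{theorem}\label{thm:excess}
Suppose that $M=M^n_{h,R}$ satisfies \eqref{eq:star}. Then the support $\Sigma$ of any $V\in\mathcal{SV}_k(M)$ satisfies
\begin{equation}\label{eq:excess}
\frac1\cA\int_{\Sigma\cap B}\big(1-E(x,T_x)\big)\d\cH^k_g+\frac{\cH^k_g(\Sigma\cap\pr B)}{\beta_kh(R)^k}\ge1 .
\end{equation}
\end{theorem}
\begin{proof}
By Lemma \ref{lem:support}, the approximate tangent plane $T_x$ exists at $\cH^k$-almost every $x\in\Sigma$. Fix such an $x$, and suppose that $q\in\Omega'$ has $\xi(q)=x$. Then $2(q-x)\cdot w\le|w|^2$ whenever $x+w\in\Sigma$. Blowing up at $x$ shows that $T_x$ lies in $\{w:(q-x)\cdot w\le0\}$, so $q-x\perp T_x$. Thus
\begin{equation}\label{eq:fibres}
\Omega'\cap\xi^{-1}(x)\subset N(x,T_x).
\end{equation}
In the same way, $\Sigma\subset\overline B$ implies that $T_x\perp x$ if $x\in\pr B$.

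By \eqref{eq:alex} and \cite[3.1.8]{Fe69}, $\Omega'$ is a countable disjoint union of bounded measurable sets on each of which $\xi$ is Lipschitz. The target $\Sigma$ is $(\cH^k,k)$-rectifiable, so the coarea formula \cite[3.2.22]{Fe69} applies on each of these sets, with Jacobian $J$. Using in turn Lemma \ref{lem:total}, Lemma \ref{lem:jacobian}, the coarea formula and \eqref{eq:fibres}, we find
\[
\begin{split}
\frac{\beta_{n-1}}{\beta_{k-1}}\cA&=\int_{\Omega'}F(\xi(q),q)\,\Lambda(\xi(q),q)^{-k}\d q
\le\int_{\Omega'}F(\xi(q),q)\,J(q)\d q\\
&=\int_\Sigma\int_{\Omega'\cap\xi^{-1}(x)}F(x,q)\d\cH^{n-k}(q)\d\cH^k(x)\\
&\le\int_\Sigma\int_{N(x,T_x)}F(x,q)\d\cH^{n-k}(q)\d\cH^k(x).
\end{split}
\]
Lemma \ref{lem:fibre} now gives
\[
\cA\le\int_{\Sigma\cap B}(1-E)\,\psi^{-k}\d\cH^k+\frac{\cA}{\beta_k}\cH^k(\Sigma\cap\pr B).
\]
This is \eqref{eq:excess}, because $\cH^k_g=h(R)^k\cH^k$ on $\pr B$.
\end{proof}

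\begin{proof}[Proof of Theorem \ref{thm:general}(ii)]
Since $\|V\|\ge\cH^k_g|_\Sigma$ and $E\ge0$, inequality \eqref{eq:main} follows from \eqref{eq:excess}. Equatorial balls and great $k$-spheres of $\pr M$ belong to $\mathcal{SV}_k(M)$ and give equality.

Conversely, suppose that equality holds. Then $E=0$, and so $x^\perp=0$, at $\mu$-almost every point of $B$. Recall that a stationary integral cone with density $1$ at its vertex is a plane of multiplicity one, by Allard's theorem \cite[\S24]{Si83}.

Case 1: $\mu(B)>0$. By \eqref{eq:stat2}, $V$ is stationary in $B$ for the Euclidean metric. As $x^\perp=0$, it is a cone in $B$, with $\mu(B_\rho)=\Theta\alpha_k\rho^k$ for $0<\rho\le1$; see \cite[\S17 and the proof of Theorem 19.3]{Si83}. Here $\Theta>0$, so $0\in\Sigma$ and $\Theta\ge1$. Integrating $\psi^{-k}$ gives $\|V\|(B)=\Theta\cA$. Equality in \eqref{eq:main} then forces $\Theta=1$ and $\|V\|(\pr B)=0$, so $V$ is an equatorial ball of multiplicity one.

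Case 2: $\mu(B)=0$. By \eqref{eq:stat}, $V$ is a stationary integral varifold in the unit sphere $\pr B$, and equality gives $\mu(\pr B)=\beta_k$. The cone over $V$ is stationary with density $1$ at the origin. So $V$ is a great $k$-sphere of multiplicity one.
\end{proof}

\subsection{Varifolds realising the width}

\begin{corollary}\label{cor:mass}
Suppose that $M=M^n_{h,R}$ satisfies \eqref{eq:star}. Then
\[
\min_{V\in\mathcal{SV}_k(M)}\mathbf M(V)=\min\{\omega^k(M),\ \beta_kh(R)^k\}.
\]
If $\pr M$ is convex, that is, $h'(R)\ge0$, then this minimum is $\omega^k(M)$, and it is attained only by equatorial balls of multiplicity one.
\end{corollary}
\begin{proof}
The first statement follows from Theorem \ref{thm:general}(i) and (ii). If $h'(R)\ge0$, then $\psi'(1)\le\frac12\psi(1)$ by \eqref{eq:dpsi}. Convexity gives $\psi(u)\ge\psi(1)\frac{1+u}2$ on $[0,1]$, so $g$ is at most the metric of a hemisphere of radius $h(R)$. Hence $\cA\le\frac12\beta_kh(R)^k$, and the second statement follows from the equality case of \eqref{eq:main}.
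\end{proof}

\begin{remark}
The width is the mass of some $V\in\mathcal{SV}_k(M)$, by \cite{Al65} (see \cite[Proposition 2.1]{Zh22}). So when $\pr M$ is convex, this section gives a second proof that $\omega^k(M)\ge\cA$. This is Gromov's direct method \cite{Gr83}, which was carried out for $K=0$ in \cite{Zh22}.

Zhang-Zhu \cite{ZZ26} have recently shown that a free boundary stationary varifold which is almost minimising mod $2$ in small relative annuli is integral, and that the second fundamental form of $\pr M$ has zero trace on $T_x$ at $\|V\|$-almost every $x\in\pr M$. Such a varifold has no boundary mass when $h'(R)\neq0$. Given their result, \eqref{eq:main} shows that for every $R$ the equatorial balls are the only varifolds of this kind with mass $\omega^k(M)$.
\end{remark}

\section{Estimates for free boundary minimal submanifolds}\label{sec:estimates}

In this section we return to smooth submanifolds, and then test the hypotheses on the ambient space. We abbreviate areas by $|\cdot|$.

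\subsection{Area and isoperimetric bounds}

\begin{proof}[Proof of Theorem \ref{thm:general}(iii) and Theorem \ref{thm:main}]
Let $Z\subset\Sigma$ be the set of points mapped to $\pr M$. If $Z$ has measure zero, then the associated varifold has no boundary mass, and the bound and its equality case follow from Theorem \ref{thm:general}(ii).

Otherwise, note that $\nabla^\Sigma r$ and $\Delta_\Sigma r$ vanish almost everywhere on the level set $Z$. Minimality gives $\Delta_\Sigma r=\frac{h'}h(k-|\nabla^\Sigma r|^2)$, so $h'(R)=0$, and Corollary \ref{cor:mass} applies.

Theorem \ref{thm:main} is the case $h=\sn_K$ of parts (i) and (iii).
\end{proof}

The next corollary extends \cite[Corollary 5.3]{Zh22} from embedded hypersurfaces to immersions of any codimension. The case $K=0$ is due to Brendle \cite{Br12}.

\begin{corollary}\label{cor:iso}
Let $K\le0$, and let $\Sigma^k$ be a free boundary minimal submanifold of $B^n_{R;K}$. Define $s$ by $|B^k_{s;K}|=|\Sigma|$. Then
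\[
|\pr\Sigma|\ge|\pr B^k_{s;K}|\ge|\pr B^k_{R;K}|\qquad\text{and}\qquad
\frac{|\pr\Sigma|^k}{|\Sigma|^{k-1}}\ge\frac{|\pr B^k_{R;K}|^k}{|B^k_{R;K}|^{k-1}} .
\]
\end{corollary}
\begin{proof}
Let $h=\sn_K$ and
\[
\varphi(r)=\frac{|B^k_{r;K}|}{|\pr B^k_{r;K}|}=\int_0^r\Big(\frac{h(r-t)}{h(r)}\Big)^{k-1}\d t .
\]
Since $h$ is log-concave, $\varphi$ is increasing. Since $h'$ is nondecreasing, $k\varphi h'\ge h$. As in \cite{FM19,Zh22}, we compute in the metric $g$ that
\[
\div_\Sigma(\varphi\,\pr_r)=|\nabla^\Sigma r|^2+k\varphi\frac{h'}h\big(1-|\nabla^\Sigma r|^2\big)\ge1 .
\]
Hence $|\Sigma|\le\varphi(R)|\pr\Sigma|$. By Theorem \ref{thm:main} we have $s\ge R$, so $|\pr\Sigma|\ge|\Sigma|/\varphi(s)=|\pr B^k_{s;K}|$. Likewise $|\pr\Sigma|^k/|\Sigma|^{k-1}\ge\varphi(R)^{-k}|\Sigma|\ge\varphi(R)^{-k}|B^k_{R;K}|$, which is the last inequality.
\end{proof}

Self-shrinkers and self-expanders of dimension $k$ are the minimal submanifolds of $e^{2c|x|^2/k}\delta$, for $c=-\frac14$ and $c=\frac14$ respectively. Freidin-McGrath \cite{FM20} obtained the following bound for two-dimensional shrinkers in small balls.

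\begin{corollary}
Let $c\in\R$ and $\rho>0$. Every free boundary minimal submanifold $\Sigma^k$ of $(\overline{B_\rho},e^{2c|x|^2/k}\delta)$ satisfies
\[
\int_\Sigma e^{c|x|^2}\ge\int_{\R^k\cap B_\rho}e^{c|x|^2},
\]
where the integrals use Euclidean area. Equality holds only for flat $k$-balls through the origin.
\end{corollary}
\begin{proof}
After rescaling to the unit ball, $\psi(u)=\rho^{-1}e^{-c\rho^2u/k}$ is convex. Apply Lemma \ref{lem:convex} and Theorem \ref{thm:general}(iii).
\end{proof}

\subsection{Other ambient spaces}

Rotational symmetry alone does not suffice for Theorem \ref{thm:general}.

\begin{remark}
Consider the ellipsoid $\{x_0^2/b^2+|x|^2=1\}\subset\R\times\R^n$. Where $|x|=\sin\theta$, its principal curvatures are $b/w^3$ along the meridian and $b/w$ along the parallels, with $w^2=\cos^2\theta+b^2\sin^2\theta$. So the geodesic balls about a pole satisfy \eqref{eq:star} exactly when $b\le1$.

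For any $b>1$, the complement $M$ of a sufficiently small polar cap has equatorial area greater than $\beta_k$. However, a great $k$-sphere of $\{x_0=0\}$ is minimal with area $\beta_k$. Also, fixing $x_0,x_{k+2},\dots,x_n$ sweeps out $M$ by pieces of round $k$-spheres of radius at most $1$. Thus all three parts of Theorem \ref{thm:general} fail for $M$.
\end{remark}

Next, consider a geodesic ball of radius $R$ in a complete, simply connected manifold with sectional curvature at most $K\le0$. Normal coordinates give a $1$-Lipschitz diffeomorphism onto $B^n_{R;K}$, so the width is at least $\area(B^k_{R;K})$; compare \cite{AK20}. The area bound has no such extension.

\begin{proposition}\label{prop:counter}
Let $2\le k<n$ and $\epsilon>0$. There is a constant $C$ with the following property. For all sufficiently large $R$, there is a complete metric on $\R^n$ with sectional curvatures in $(-1-\epsilon,-1+\epsilon)$, in which some geodesic ball of radius $R$ contains an embedded free boundary minimal $k$-disk of area at most $C$.
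\end{proposition}
\begin{proof}
We bend a totally geodesic disk far from the centre until it meets the boundary orthogonally, and then adjust the metric to make it minimal. Write the hyperbolic metric as
\[
g_0=\d t^2+\cosh^2t\,(\d s^2+\sinh^2s\,g_{\Sph^{n-2}}).
\]
Let $R>L\ge2$, and define $d>0$ by $\cosh R=\cosh d\cosh L$. All estimates below are uniform in $d$. The distance $r$ from the point $p=\{s=0,\,t=-d\}$ satisfies $r\ge s$ and
\[
\cosh r=\cosh d\cosh t\cosh s+\sinh d\sinh t .
\]
Fix $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=0$ and $\chi'(0)=1$, and set
\[
\tau(s)=\frac{\tanh d}{\sinh L}\,\chi(s-L).
\]
Let $\Gamma^k$ be the submanifold on which $t=\tau(s)$ and the angular variable lies in a fixed great sphere $\Sph^{k-1}\subset\Sph^{n-2}$. For large $L$, the function $r$ is strictly increasing in $s$ along $\Gamma$. So $\Sigma=\Gamma\cap\{r\le R\}$ is the disk $\Gamma\cap\{s\le L\}$, and $|\Sigma|\le2|B^k_{L;-1}|$. Along $\pr\Sigma$, the gradient $\nabla r$ is parallel to $\pr_s+\tau'(L)\pr_t$. Hence $\Sigma$ meets $\{r=R\}$ orthogonally.

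By symmetry, the mean curvature vector of $\Gamma$ is $H=b(s)\nabla(t-\tau(s))$. Here $b$ is a smooth function of $(\tau,\tau',\tau'',\coth s)$ which vanishes when $\tau=\tau'=\tau''=0$. So $b$ is supported in $\{|s-L|<1\}$, and $\|b\|_{C^2}=O(e^{-L})$. Put $m(s)=k-|\nabla^\Gamma r|^2\ge1$, and define
\[
u=\frac{b(s)}{m(s)}\,\chi(t-\tau(s)),\qquad g=\d r^2+e^{2u}(g_0-\d r^2).
\]
On the compact support of $u$ we have $r\ge s\ge1$ and $|t|\le2$, so the covariant derivatives of $r,s,t$ of each positive order are uniformly bounded there. Therefore $\|g-g_0\|_{C^2(g_0)}=O(e^{-L})$, and we fix $L$ so large that $g$ has the required pinching. The metric $g$ is complete, and $r$ is still the distance from $p$.

Since $u=0$ on $\Gamma$, the area of $\Sigma$ and the orthogonality along $\pr\Sigma$ are unchanged. On any $k$-plane $S$, the ratio of the area elements of $g$ and $g_0$ is $1+u\,(k-|\pi_S\nabla r|^2)+O(u^2)$. So the first variation of the $g$-area of $\Gamma$ along a compactly supported field $X$ is
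\[
\int_\Gamma g_0(m\nabla u-H,X).
\]
This vanishes, because $m\nabla u=H$ along $\Gamma$. Thus $\Sigma$ is minimal for $g$, and we may take $C=2|B^k_{L;-1}|$.
\end{proof}

\begin{thebibliography}{FM20}

\bibitem[AK20]{AK20} A. Akopyan and R. Karasev, \emph{Waist of balls in hyperbolic and spherical spaces}, Int. Math. Res. Not. (2020); arXiv:1702.07513.

\bibitem[Al65]{Al65} F. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem[Al86]{Al86} F. Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. \textbf{35} (1986).

\bibitem[AS96]{AS96} L. Ambrosio and H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. \textbf{43} (1996).

\bibitem[Br12]{Br12} S. Brendle, \emph{A sharp bound for the area of minimal surfaces in the unit ball}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Br21]{Br21} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021).

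\bibitem[Fe69]{Fe69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[FS11]{FS11} A. Fraser and R. Schoen, \emph{The first Steklov eigenvalue, conformal geometry, and minimal surfaces}, Adv. Math. \textbf{226} (2011).

\bibitem[FM19]{FM19} B. Freidin and P. McGrath, \emph{Area bounds for free boundary minimal surfaces in a geodesic ball in the sphere}, J. Funct. Anal. \textbf{277} (2019); arXiv:1810.05046.

\bibitem[FM20]{FM20} B. Freidin and P. McGrath, \emph{Sharp area bounds for free boundary minimal surfaces in conformally Euclidean balls}, Int. Math. Res. Not. (2020); arXiv:1510.01988.

\bibitem[Gr83]{Gr83} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983).

\bibitem[Gr10]{Gr10} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[GJ86]{GJ86} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{13} (1986).

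\bibitem[Gu07]{Gu07} L. Guth, \emph{The width-volume inequality}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[HK78]{HK78} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

\bibitem[LZ21]{LZ21} M. Li and X. Zhou, \emph{A maximum principle for free boundary minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{29} (2021).

\bibitem[Sa18]{Sa18} M. Santilli, \emph{ABP inequalities for singular submanifolds of bounded mean curvature}, arXiv:1809.02198.

\bibitem[Sa19]{Sa19} M. Santilli, \emph{Normal bundle and Almgren's geometric inequality for singular varieties of bounded mean curvature}, arXiv:1903.10379.

\bibitem[Si83]{Si83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Vi09]{Vi09} C. Villani, \emph{Optimal transport: old and new}, Springer, 2009.

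\bibitem[Wh10]{Wh10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. \textbf{18} (2010).

\bibitem[ZZ26]{ZZ26} T. Zhang and Z. Zhu, \emph{Free-boundary minimal varifolds I: zero boundary mass}, arXiv:2611.30322.

\bibitem[Zh22]{Zh22} J. J. Zhu, \emph{Widths of balls and free boundary minimal submanifolds}, arXiv:2203.10031.

\end{thebibliography}

\end{document}
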